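\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{a4wide}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\mathbin{\llcorner}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Degenerate diffusion fluxes have bounded variation]
{Degenerate diffusion fluxes have bounded variation:\\
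An endpoint Hessian estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be the entropy solution of $\partial_tu+\dive f(u)=\Delta\varphi(u)$ in
$\R^d$, where $|f'|\le M$, $0\le\varphi'\le L$ and $u(0)=u_0\in\BV\cap L^\infty$.
We prove that the diffusive flux $\nabla\varphi(u)$ has bounded variation at almost
every time, and that
\[
 \int_0^T|D^2\varphi(u(t))|(\R^d)\,dt\le 3\bigl(\sqrt{dLT}+MT\bigr)\,|Du_0|(\R^d).
\]
The dimension is arbitrary and $\varphi$ may degenerate in any way. It follows that
the flux has strong traces on shocks, and that the pointwise jump conditions known on
the line hold in every dimension. For the two-phase Stefan problem, the heat flux is
an $\SBV$ field and the Hessian of the temperature belongs to $L^p$ of the two phases
for every $p<3/2$. An example shows that the flux can fail to be $\BV$ at all times
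if $u_0$ is only bounded and integrable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $1<p<\infty$, the Calder\'on--Zygmund inequality bounds the Hessian of a function
in $L^p$ by its Laplacian. There is no such bound in $L^1$ when $d\ge2$, see
\cite{Ornstein}. This is an obstacle for degenerate diffusion equations, whose basic
estimates come from contraction in $L^1$: at best they show that the divergence of the
flux is a measure, and they give no bound for its other derivatives. Here we show that
all spatial derivatives of the flux are measures, as soon as the initial datum has
bounded variation. The main example is the two-phase Stefan problem. The proof uses no
property of the nonlinearity beyond monotonicity and Lipschitz continuity, so we give
it for general convection--diffusion equations.

Consider the Cauchy problem
\begin{equation}\label{eq:main}
 \partial_tu+\dive f(u)=\Delta\varphi(u)\quad\text{in }\R^d\times(0,\infty),
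 \qquad u(0)=u_0,
\end{equation}
where $f:\R\to\R^d$ and $\varphi:\R\to\R$ are Lipschitz, $\varphi(0)=0$, and
\begin{equation}\label{eq:hyp}
 |f'|\le M,\qquad 0\le\varphi'\le L,\qquad u_0\in\BV(\R^d)\cap L^\infty(\R^d).
\end{equation}
The function $\varphi$ may be constant on intervals, so solutions can be
discontinuous. They are understood in the entropy sense, recalled in
Section~\ref{sbsct:entropy}. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}, let $u$ be the entropy solution of \eqref{eq:main}, and set
$v:=\varphi(u)$. Then $\nabla v(t)\in\BV(\R^d;\R^d)$ for almost every $t>0$, and
\begin{equation}\label{eq:hessian}
 \int_0^T|D^2v(t)|(\R^d)\,dt\le 3\bigl(\sqrt{dLT}+MT\bigr)\,|Du_0|(\R^d)
\end{equation}
for every $T>0$. Moreover $u\in\BV(\R^d\times(0,T))$ and, for $0\le s<t$,
\begin{equation}\label{eq:time}
 \|u(t)-u(s)\|_{L^1(\R^d)}\le|Du_0|(\R^d)\int_s^t\Bigl(\sqrt{dL/r}+2M\Bigr)\,dr.
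\end{equation}
\end{theorem}

The estimates depend on the nonlinearities only through their Lipschitz constants.
Since $u$ is bounded, locally Lipschitz $f$ and $\varphi$ are allowed too. A nonzero
constant state at infinity can be removed by translating the variable $u$. The factor
$\sqrt{LT}$ has the right order, as one sees from the heat equation with the
characteristic function of a cube as datum.

The $\BV$ theory of \eqref{eq:main} goes back to Vol'pert and Hudjaev \cite{VH}. If
one assumes in addition that $\Delta\varphi(u_0)$ is a finite measure, then
$\partial_tu$ and $\Delta v$ remain measures for all times. For $d=1$ this already says
that the flux is $\BV$, and the one-dimensional theory is built on this fact
\cite{WuYin,EvjeKarlsen}. For $d\ge2$ it gives only $\nabla v\in W^{s,1}_\loc$ for
$s<1$, and one works with weak normal traces of divergence-measure fields, as in
\cite{MPT}. The estimates for $u^m$ obtained in \cite{GST} for the porous medium
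equation, with $L^1$ data and forcing, also have order less than two. To our
knowledge, the $\BV$ regularity of the flux was open for every $d\ge2$, even for the
Stefan problem with smooth data.

Our first application is the pointwise form of the jump conditions, obtained for $d=1$
by Wu and Yin \cite{WuYin}. Let $J\subset\R^d\times(0,\infty)$ be the space-time jump
set of $u$, with traces $u^-<u^+$ and unit normal $N=(N_x,N_t)$ pointing towards
$u^+$. Let $J_t:=\{x:(x,t)\in J\}$. Where $N_x\ne0$, the spatial normal and the normal
speed of $J$ are
\[
 n:=N_x/|N_x|,\qquad \sigma:=-N_t/|N_x|.
\]

\begin{theorem}[Jump conditions]\label{thm:jump}
In the setting of Theorem~\ref{thm:main}, $N_x\neq0$ at $\Hs^d$-almost every point of
$J$. For almost every $t$ and $\Hs^{d-1}$-almost every $x\in J_t$, we have
$\varphi(u^-)=\varphi(u^+)$, the strong one-sided traces of $\nabla v(t)$ are of the
form $p^\pm n$ with $p^\pm\ge0$, and the function $H(k):=f(k)\cdot n-\sigma k$
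satisfies
\begin{equation}\label{eq:jump}
 H(u^+)-p^+=H(u^-)-p^-\le H(k)\qquad\text{for all }k\in[u^-,u^+].
\end{equation}
\end{theorem}

The two-phase Stefan problem corresponds to
\begin{equation}\label{eq:stefan}
 f=0,\qquad\varphi(u)=k_1\max\{u,0\}+k_2\min\{u+1,0\},\qquad k_1,k_2>0.
\end{equation}
Here $u$ is the enthalpy and $v$ is the temperature. The temperature is continuous
\cite{CE}, and the free boundary is regular under Lipschitz and nondegeneracy
assumptions \cite{ACS}; see \cite{FGJ,PV} for recent work. We need no assumption on the
free boundary, and mushy regions are allowed. The equality in \eqref{eq:jump} becomes
the classical Stefan condition $\sigma(u^+-u^-)=p^--p^+$. The next result describes the
measure $D^2v$ more precisely. Its first part applies to \eqref{eq:stefan} with
$Z=\{0\}$, and its second part to the porous medium equation with data of either sign.
We write $\nabla^2_\ap v$ for the density of the absolutely continuous part of $D^2v$.

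\begin{theorem}[Structure of the Hessian]\label{thm:structure}
In the setting of Theorem~\ref{thm:main}, let $f=0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Assume that $\varphi'\ge l>0$ a.e.\ outside $\varphi^{-1}(Z)$, where $Z\subset\R$
is finite. Then, for almost every $t$, $\nabla v(t)\in\SBV(\R^d;\R^d)$, and the singular
part of $D^2v(t)$ is concentrated on the set where the approximate limit of $v(t)$
belongs to $Z$. Moreover,
\begin{equation}\label{eq:threehalves}
 \sup_{\tau>0}\int_\tau^{2\tau}\!\!\int_{\{v\notin Z\}}|\nabla_\ap^2v|^{3/2}\,dx\,dt<\infty,
 \qquad
 \int_0^T\!\!\int_{\{v\notin Z\}}|\nabla_\ap^2v|^{p}\,dx\,dt<\infty
\end{equation}
for all $T>0$ and $1\le p<3/2$.
\item Assume that $\varphi'>0$ a.e. Then $u\in W^{1,1}(\R^d\times(0,T))$ and
$v\in L^1(0,T;W^{2,1}(\R^d))$ for all $T>0$.
\end{enumerate}
\end{theorem}

The second integral in \eqref{eq:threehalves} can be infinite for $p=3/2$: in the heat
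equation example above, $|D^2v|$ has order $1/t$ on a layer of width $\sqrt t$. We do
not claim that $3/2$ is optimal away from $t=0$.

Finally, the assumption $u_0\in\BV$ cannot be dropped, not even if one only asks for
regularity at positive times. The failure of the Calder\'on--Zygmund inequality in
$L^1$ does occur among solutions of the Stefan problem.

\begin{theorem}[Failure for bounded data]\label{thm:example}
Let $d=2$ and consider \eqref{eq:stefan} with $k_1=k_2=1$. There is
$u_0\in L^1(\R^2)\cap L^\infty(\R^2)$ such that, for every $t\ge0$, the temperature
$v(t)$ is Lipschitz and $\Delta v(t)$ is a finite measure, but
$\nabla v(t)\notin\BV_\loc(\R^2;\R^2)$.
\end{theorem}

\subsection{Sketch of the proof}\label{sbsct:sketch}
Take a smooth solution and let $\nu:=\nabla v/|\nabla v|$. We split
\[
 D^2v=(\Delta v)\,\nu\otimes\nu+K,\qquad |K|\le\sqrt d\,|\nabla v|\,|\nabla\nu|.
\]
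The first term carries the concentration on shocks. The second one only records how the
direction of the flux rotates.

For the first term we use that $\nabla u$ solves the linearized equation, and that
$2t\,\partial_tu+x\cdot\nabla u$ solves it up to a lower order term. Comparing the two
representation formulas bounds $t\|\partial_tu\|_{L^1}$ by $|Du_0|(\R^d)$ times the
distance over which the linearized equation moves mass in time $t$. The use of scaling
to bound time derivatives is due to B\'enilan and Crandall \cite{BC}. Since we only
dilate space and time, $\varphi$ need not be homogeneous.

The main point is the second term. The total variation of $u$ is known to decrease in
time. We keep the term that is usually discarded in the proof of this fact, and obtain
\[
 \int_0^\infty\!\!\int_{\R^d}|\nabla v|\,|\nabla\nu|^2\,dx\,dt\le|Du_0|(\R^d).
\]
The weight is $|\nabla v|$, whose integral is at most $L|Du_0|(\R^d)$. Hence the
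Cauchy--Schwarz inequality bounds $K$ in $L^1$, however much $\varphi$ degenerates.
Up to the weight, the integrand is the geometric quantity of Sternberg and Zumbrun
\cite{SZ}. For stable solutions of semilinear elliptic equations, that quantity was
combined with a bound on the Laplacian to estimate the Hessian by Cabr\'e, Figalli,
Ros-Oton and Serra \cite{CFRS}. In our setting the decay of the total variation takes
the place of stability.

\subsection{AI content disclosure}
The arguments and the text of this paper were produced by a generative AI system.

\section{Preliminaries}

\subsection{General notation}
The symbols $\nabla$, $\dive$, $\Delta$, $D$ and $D^2$ act on the space variables only.
Vectors and matrices carry the Euclidean norm, and $\Hs^k$ is the $k$-dimensional
Hausdorff measure. Integrals without a domain are taken over $\R^d$, and $\|\cdot\|_p$
is the norm of $L^p(\R^d)$. For a smooth vector field $z$, both $z/|z|$ and its
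derivatives are defined to be zero on $\{z=0\}$.

\subsection{Entropy solutions and smooth solutions}\label{sbsct:entropy}

\begin{definition}
A bounded function $u\in C([0,\infty);L^1(\R^d))$ is an \textbf{entropy solution} of
\eqref{eq:main} if $u(0)=u_0$, $\nabla\varphi(u)\in L^2(\R^d\times(0,T))$ for all
$T>0$, and
\begin{equation}\label{eq:entropy}
 \partial_t|u-k|+\dive\bigl(\sgn(u-k)(f(u)-f(k))\bigr)-\Delta|\varphi(u)-\varphi(k)|\le0
\end{equation}
in the sense of distributions, for every $k\in\R$.
\end{definition}

Taking $|k|$ large shows that entropy solutions are distributional solutions.

\begin{theorem}[\cite{Carrillo,KR}]\label{thm:unique}
If $f$ and $\varphi$ are Lipschitz, $\varphi$ is nondecreasing and
$u_0\in L^1\cap L^\infty$, then \eqref{eq:main} has at most one entropy solution.
\end{theorem}

We call the data \emph{smooth} if, in addition to \eqref{eq:hyp}, $f$ and $\varphi$ are
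$C^\infty$, $\inf\varphi'>0$ and $u_0\in C_c^\infty(\R^d)$. In this case the classical
theory \cite{LSU} gives a smooth solution, which is also the entropy solution. It
satisfies $\|u(t)\|_p\le\|u_0\|_p$ for $p=1,\infty$, and on bounded time intervals $u$
and all its derivatives are bounded and have Gaussian decay in $x$. For such a solution
we set
\[
 a:=\varphi'(u),\qquad b:=f'(u),\qquad \Lin z:=\partial_tz+\dive(bz)-\Delta(az).
\]
Thus $0<a\le L$, $|b|\le M$ and $\nabla v=a\nabla u$. Differentiating \eqref{eq:main}
gives
\begin{equation}\label{eq:linearized}
 \Lin(\partial_iu)=0,\qquad i=1,\dots,d.
\end{equation}

\subsection{Functions of bounded variation}\label{sbsct:BV}
We use the following facts from \cite[Chapters~2 and~3]{AFP}. Let
$q\in\BV_\loc(\R^d;\R^m)$, and denote by $\tilde q$ its approximate limit in the $L^1$
sense.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} The measure $Dq$ vanishes on $\Hs^{d-1}$-null sets. Outside such a set,
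every point is a jump point of $q$ or a point where $\tilde q$ exists. The jump set is
countably rectifiable, and it is $\Hs^{d-1}$-null if $q\in W^{1,1}_\loc$.
\item\label{B2} The Cantor part $D^cq$ vanishes on sets which are $\sigma$-finite for
$\Hs^{d-1}$, and $|Dq|(\{\tilde q=0\})=0$.
\item\label{B3} On a countably $\Hs^{d-1}$-rectifiable set $\Gamma$ oriented by $n$, the
strong one-sided traces $q^\pm$ exist $\Hs^{d-1}$-a.e., and
$Dq\res\Gamma=(q^+-q^-)\otimes n\,\Hs^{d-1}\res\Gamma$.
\end{enumerate}
If $u\in\BV(\R^d\times(0,T))$, the coarea formula on its jump set $J$ reads
\begin{equation}\label{eq:coarea}
 |N_x|\,\Hs^d\res J=(\Hs^{d-1}\res J_t)\otimes dt.
\end{equation}
By slicing, for almost every $t$ the set $J_t$ agrees with the jump set of $u(t)$ up to
an $\Hs^{d-1}$-null set, with normal $n=N_x/|N_x|$ and the same traces $u^\pm$.

\section{Technical tools}

In the first two lemmas the data are smooth.

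\subsection{Kato's inequality with a remainder}

\begin{lemma}\label{lem:kato}
Let $z:\R^d\times[0,T]\to\R^m$ be smooth, with $z$ and its derivatives rapidly
decreasing in $x$. Assume that $\Lin z=0$ componentwise, and let $\omega:=z/|z|$. Then
\[
 \int|z(T)|\,dx+\int_0^T\!\!\int a|z|\,|\nabla\omega|^2\,dx\,dt\le\int|z(0)|\,dx.
\]
\end{lemma}

\begin{proof}
Set $w:=az$ and $w_\eps:=(\eps^2+|w|^2)^{1/2}$. Since $a>0$, we have $w=|w|\omega$.
A direct computation gives
\[
 \Delta w_\eps=\frac{w\cdot\Delta w}{w_\eps}+\frac{|\nabla w|^2-|\nabla w_\eps|^2}{w_\eps}.
\]
On $\{w\ne0\}$ we have $|\nabla w|^2=|\nabla|w||^2+|w|^2|\nabla\omega|^2$ and
$|\nabla w_\eps|\le|\nabla|w||$. On $\{w=0\}$ we have $\nabla w_\eps=0$. Since
$\int\Delta w_\eps\,dx=0$, it follows that
\[
 \int\frac{|w|^2}{w_\eps}|\nabla\omega|^2\,dx\le-\int\frac{w}{w_\eps}\cdot\Delta w\,dx.
\]
Letting $\eps\downarrow0$, by monotone and dominated convergence we obtain
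\[
 \int|w|\,|\nabla\omega|^2\,dx\le-\int\omega\cdot\Delta w\,dx.
\]
Finally, $\Lin z=0$ and the chain rule give
$\omega\cdot\Delta w=\partial_t|z|+\dive(b|z|)$ almost everywhere. We conclude by
integrating in time.
\end{proof}

\subsection{Displacement of mass under the linearized equation}
The operator $\Lin$ is uniformly parabolic, with smooth bounded coefficients on bounded
time intervals. It therefore has a fundamental solution $G(x,t;y,s)\ge0$ with Gaussian
bounds, and bounded classical solutions of $\Lin z=h$ are given by Duhamel's formula,
see \cite{Friedman}. Since $\Lin$ is in divergence form, $\int G(x,t;y,s)\,dx=1$.

\begin{lemma}\label{lem:moment}
For every $y\in\R^d$ and $t>0$,
\[
 \int|x-y|\,G(x,t;y,0)\,dx\le\sqrt{2dLt}+2Mt.
\]
\end{lemma}

\begin{proof}
Let $m(t):=\int|x-y|^2G(x,t;y,0)\,dx$. Then $m(0+)=0$, and integration by parts gives
\[
 m'(t)=\int\bigl(2d\,a+2b\cdot(x-y)\bigr)G\,dx\le2dL+2M\sqrt{m(t)}.
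\]
Hence $R:=\sup_{(0,t]}\sqrt m$ satisfies $R^2\le2dLt+2MtR$, so that
$R\le\sqrt{2dLt}+2Mt$. The integral in the statement is at most $\sqrt{m(t)}\le R$.
\end{proof}

\subsection{Absolute values of functions with bounded Hessian}
The next lemma is known, see \cite{Savare}. It is used only in
Section~\ref{sct:consequences}, and we include its short proof.

\begin{lemma}\label{lem:modulus}
Let $w\in W^{1,1}(\R^d)$ with $\nabla w\in\BV(\R^d;\R^d)$, and let $c\in\R$. Then
$\nabla|w-c|\in\BV(\R^d;\R^d)$ and
\[
 \bigl|D^2|w-c|\bigr|(\R^d)\le(1+\sqrt d)\,|D^2w|(\R^d).
\]
\end{lemma}

\begin{proof}
Suppose first that $w\in C_c^\infty(\R^d)$, and let $\beta$ be smooth and convex with
$|\beta'|\le1$. We have $D^2\beta(w)=\beta'(w)D^2w+\beta''(w)\nabla w\otimes\nabla w$ and
\[
 \int\beta''(w)|\nabla w|^2\,dx=-\int\beta'(w)\Delta w\,dx\le\sqrt d\,\|D^2w\|_1.
\]
Thus $\|D^2\beta(w)\|_1\le(1+\sqrt d)\|D^2w\|_1$. Now let $\beta\to|\cdot-c|$ uniformly,
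approximate a general $w$ by cut-off and mollification, and use the lower
semicontinuity of the total variation.
\end{proof}

\section{Control of the Laplacian and of the rotation of the flux}\label{sct:apriori}

In this section the data are smooth, and we write
\[
 P:=\|\nabla u_0\|_1,\qquad \nu:=\frac{\nabla v}{|\nabla v|}=\frac{\nabla u}{|\nabla u|},
 \qquad K:=D^2v-(\Delta v)\,\nu\otimes\nu.
\]
Since $D^2v=0$ almost everywhere on $\{\nabla v=0\}$, the same is true of $K$. We read
$|K|^2/|\nabla v|$ as zero on that set.

\begin{proposition}[Rotation of the flux]\label{prop:rotation}
We have $\|\nabla u(t)\|_1\le P$ for all $t\ge0$, and
\begin{equation}\label{eq:K}
 \int_0^\infty\!\!\int\frac{|K|^2}{|\nabla v|}\,dx\,dt\le dP,
 \qquad
 \int_0^\infty\|K(t)\|_1^2\,dt\le dLP^2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:linearized} we may apply Lemma~\ref{lem:kato} to $z=\nabla u$. Since
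$a|z|=|\nabla v|$, we obtain
\begin{equation}\label{eq:dissipation}
 \|\nabla u(T)\|_1+\int_0^T\!\!\int|\nabla v|\,|\nabla\nu|^2\,dx\,dt\le P
 \qquad\text{for all }T>0.
\end{equation}
If $d=1$ then $K=0$ almost everywhere, so let $d\ge2$. At a point where
$\nabla v\neq0$ we have
\[
 |\nabla v|\,\nabla\nu=(I-\nu\otimes\nu)D^2v.
\]
In an orthonormal basis whose last vector is $\nu$, write
\[
 D^2v=\begin{pmatrix}S&\xi\\ \xi^{T}&\gamma\end{pmatrix},
 \qquad\text{so that}\qquad
 |\nabla v|\,\nabla\nu=\begin{pmatrix}S&\xi\\0&0\end{pmatrix},
 \qquad
 K=\begin{pmatrix}S&\xi\\ \xi^{T}&-\tr S\end{pmatrix}.
\]
As $(\tr S)^2\le(d-1)|S|^2$, this gives
\[
 |K|^2\le d|S|^2+2|\xi|^2\le d\,|\nabla v|^2|\nabla\nu|^2.
\]
The first bound in \eqref{eq:K} now follows from \eqref{eq:dissipation}. The second one
follows from the first, because
\[
 \|K(t)\|_1^2\le\|\nabla v(t)\|_1\int\frac{|K|^2}{|\nabla v|}\,dx
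 \le LP\int\frac{|K|^2}{|\nabla v|}\,dx.\qedhere
\]
\end{proof}

\begin{proposition}[Control of the Laplacian]\label{prop:laplacian}
For every $t>0$,
\begin{equation}\label{eq:laplacian}
 \|\partial_tu(t)\|_1\le\Bigl(\sqrt{dL/t}+2M\Bigr)P,
 \qquad
 \|\Delta v(t)\|_1\le\Bigl(\sqrt{dL/t}+3M\Bigr)P.
\end{equation}
\end{proposition}

\begin{proof}
The function $u^\lambda(x,t):=u(\lambda x,\lambda^2t)$ solves
$\partial_tu^\lambda+\lambda\dive f(u^\lambda)=\Delta\varphi(u^\lambda)$.
Differentiating at $\lambda=1$, we see that $z:=2t\,\partial_tu+x\cdot\nabla u$
satisfies
\[
 \Lin z=-b\cdot\nabla u,\qquad z(y,0)=y\cdot\nabla u_0(y).
\]
By \eqref{eq:linearized} we also have
$x\cdot\nabla u(x,t)=\int G(x,t;y,0)\,x\cdot\nabla u_0(y)\,dy$. We subtract this
identity from Duhamel's formula for $z$, and find
\[
 2t\,\partial_tu(x,t)=\int G(x,t;y,0)\,(y-x)\cdot\nabla u_0(y)\,dy
 -\int_0^t\!\!\int G(x,t;y,s)\,(b\cdot\nabla u)(y,s)\,dy\,ds.
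\]
Now take absolute values and integrate in $x$. Lemma~\ref{lem:moment} and the bound
$\|b\cdot\nabla u(s)\|_1\le MP$ give
\[
 2t\,\|\partial_tu(t)\|_1\le\bigl(\sqrt{2dLt}+3Mt\bigr)P,
\]
which implies the first estimate. The second one follows from
$\Delta v=\partial_tu+b\cdot\nabla u$.
\end{proof}

The two propositions are all that is needed for Theorem~\ref{thm:main}. For
Theorem~\ref{thm:structure} we combine them with the usual energy identities. Let
$\Sigma_\tau:=\R^d\times(\tau,2\tau)$.

\begin{lemma}[Higher integrability]\label{lem:higher}
Let $f=0$. For all $\tau>0$ and $l>0$,
\[
 \int_{\Sigma_\tau}|\partial_tv|^2\le\frac{C}{\sqrt\tau},\qquad
 \int_{\Sigma_\tau}|\nabla v|^3\le C,\qquad
 \int_{\Sigma_\tau\cap\{a\ge l\}}|D^2v|^{3/2}\le C\bigl(1+l^{-1/2}\bigr),
\]
where $C$ depends only on $d$ and on upper bounds for $L$, $P$ and $\|u_0\|_\infty$.
\end{lemma}

\begin{proof}
Multiplying the equation by $u$ and using \eqref{eq:laplacian}, we get
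\begin{equation}\label{eq:energy1}
 \int_0^t\!\!\int a|\nabla u|^2\,dx\,ds=\tfrac12\bigl(\|u_0\|_2^2-\|u(t)\|_2^2\bigr)
 \le\|u_0\|_\infty\|u(t)-u_0\|_1\le C\sqrt t.
\end{equation}
Since $\partial_tv=a\Delta v$, we have
$\frac{d}{dt}\|\nabla v\|_2^2=-2\int a|\Delta v|^2\,dx$. In particular $\|\nabla v\|_2$
is nonincreasing. As $|\nabla v|^2\le La|\nabla u|^2$, estimate \eqref{eq:energy1}
yields $\|\nabla v(\tau)\|_2^2\le C/\sqrt\tau$, and hence
\begin{equation}\label{eq:energy2}
 \int_{\Sigma_\tau}a|\Delta v|^2\le C/\sqrt\tau.
\end{equation}
This proves the first bound. By the Cauchy--Schwarz inequality, \eqref{eq:energy1} and
\eqref{eq:energy2} also give $\int_{\Sigma_\tau}|\nabla v||\Delta v|\le C$.

Next, we have $|v|\le L\|u_0\|_\infty$ and
\[
 \int|\nabla v|^3\,dx=-\int v\dive(|\nabla v|\nabla v)\,dx
 =-\int v\,|\nabla v|\,(2\Delta v+\nu\cdot K\nu)\,dx.
\]
Therefore, by \eqref{eq:K},
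\[
 \int_{\Sigma_\tau}|\nabla v|^3\le C+C\int_{\Sigma_\tau}|\nabla v||K|
 \le C+C\Bigl(\int_{\Sigma_\tau}|\nabla v|^3\Bigr)^{1/2},
\]
which proves the second bound. Finally, H\"older's inequality, \eqref{eq:K},
\eqref{eq:laplacian} and \eqref{eq:energy2} give
\begin{align*}
 \int_{\Sigma_\tau}|K|^{3/2}
 &\le\Bigl(\int_{\Sigma_\tau}\frac{|K|^2}{|\nabla v|}\Bigr)^{3/4}
 \Bigl(\int_{\Sigma_\tau}|\nabla v|^3\Bigr)^{1/4}\le C,\\
 \int_{\Sigma_\tau\cap\{a\ge l\}}|\Delta v|^{3/2}
 &\le\Bigl(\int_{\Sigma_\tau}|\Delta v|\Bigr)^{1/2}
 \Bigl(\frac1l\int_{\Sigma_\tau}a|\Delta v|^2\Bigr)^{1/2}\le Cl^{-1/2}.
\end{align*}
Since $|D^2v|\le|\Delta v|+|K|$, the third bound follows.
\end{proof}

\section{Proof of the main theorem}\label{sct:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P:=|Du_0|(\R^d)$. Choose $u_{0,j}\in C_c^\infty(\R^d)$ such that
\[
 u_{0,j}\to u_0\text{ in }L^1,\qquad\|u_{0,j}\|_\infty\le\|u_0\|_\infty,\qquad
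 P_j:=\|\nabla u_{0,j}\|_1\to P.
\]
Let $\varrho_j$ be a standard mollifier supported in $(-1/j,1/j)$, and set
\[
 f_j:=f*\varrho_j,\qquad
 \varphi_j(r):=(\varphi*\varrho_j)(r)-(\varphi*\varrho_j)(0)+r/j.
\]
These data are smooth, with $|f_j'|\le M$ and $0<\varphi_j'\le L_j:=L+1/j$. Let $u_j$ be
the corresponding solutions and $v_j:=\varphi_j(u_j)$.

By Proposition~\ref{prop:rotation}, $u_j(t)$ is bounded in $\BV(\R^d)$, uniformly in $j$
and $t$. By Proposition~\ref{prop:laplacian}, $u_j$ satisfies \eqref{eq:time} with $L_j$
and $P_j$ in place of $L$ and $P$. The Arzel\`a--Ascoli theorem gives a subsequence which
converges in $C([0,T];L^1_\loc(\R^d))$ for every $T$, and almost everywhere. By Fatou's
lemma the limit is integrable at each time and satisfies \eqref{eq:time}, so it belongs
to $C([0,\infty);L^1(\R^d))$. The inequalities \eqref{eq:entropy} pass to the limit, and
so does the energy bound
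\[
 \int_0^\infty\!\!\int|\nabla v_j|^2\,dx\,dt
 \le L_j\int_0^\infty\!\!\int\nabla u_j\cdot\nabla v_j\,dx\,dt
 \le\tfrac12L_j\|u_{0,j}\|_2^2.
\]
Hence the limit is an entropy solution, and it equals $u$ by
Theorem~\ref{thm:unique}. This proves \eqref{eq:time}. Together with
$|Du(t)|(\R^d)\le P$, it shows that $u\in\BV(\R^d\times(0,T))$.

Since $|D^2v_j|\le|\Delta v_j|+|K_j|$, estimates \eqref{eq:laplacian} and \eqref{eq:K}
give
\[
 \int_0^T\|D^2v_j(t)\|_1\,dt
 \le\bigl(2\sqrt{dL_jT}+3MT\bigr)P_j+\sqrt T\,\bigl(dL_jP_j^2\bigr)^{1/2}
 =3\bigl(\sqrt{dL_jT}+MT\bigr)P_j.
\]
For every $t$ we have $v_j(t)\to v(t)$ in $L^1_\loc$, so that
$|D^2v(t)|(\R^d)\le\liminf_j\|D^2v_j(t)\|_1$. Fatou's lemma yields \eqref{eq:hessian}.
In particular $D^2v(t)$ is a finite measure for almost every $t$. As
$|Dv(t)|(\R^d)\le LP$, for these $t$ we have $\nabla v(t)\in\BV(\R^d;\R^d)$.
\end{proof}

\section{Jump conditions and structure of the Hessian}\label{sct:consequences}

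\begin{proof}[Proof of Theorem~\ref{thm:jump}]
For $k\in\R$ set
\[
 q:=f(u)-\nabla v,\qquad q_k:=\sgn(u-k)(f(u)-f(k))-\nabla|v-\varphi(k)|.
\]
Then $\partial_tu+\dive q=0$ and $\partial_t|u-k|+\dive q_k\le0$. By
Theorem~\ref{thm:main} and Lemma~\ref{lem:modulus}, $q(t)$ and $q_k(t)$ belong to
$\BV_\loc$ for almost every $t$, and their total variations are integrable on bounded
time intervals. Hence $\dive q=(\dive q(t))\otimes dt$ as measures, and likewise for
$q_k$.

Let $J^0:=J\cap\{N_x=0\}$. By \eqref{eq:coarea}, almost every time slice of $J^0$ is
$\Hs^{d-1}$-null. By \ref{B1},
\[
 \int_{J^0}(u^+-u^-)\,d\Hs^d=|\partial_tu|(J^0)=|\dive q|(J^0)=0,
\]
and therefore $\Hs^d(J^0)=0$.

Write $[\,\cdot\,]$ for the difference of the two traces. For a Lipschitz function
$\eta$, formula \eqref{eq:coarea} now gives
\[
 (\partial_t\eta(u))\res J=[\eta(u)]\,N_t\,\Hs^d\res J
 =-\sigma\,[\eta(u)]\,(\Hs^{d-1}\res J_t)\otimes dt.
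\]
We restrict the equation and the entropy inequalities to $J$ and use \ref{B3}. For almost
every $t$, $\Hs^{d-1}$-almost every $x\in J_t$ and all rational $k$, we find
\begin{equation}\label{eq:restricted}
 -\sigma[u]+[q]\cdot n=0,\qquad-\sigma\bigl[|u-k|\bigr]+[q_k]\cdot n\le0.
\end{equation}
At these points we may also assume $\varphi(u^-)=\varphi(u^+)$, because
$v(t)\in W^{1,1}$.

Let $g^\pm$ be the traces of $\nabla v(t)$, and take a rational $k\in(u^-,u^+)$. Since
$\nabla v=0$ almost everywhere on $\{v=\varphi(k)\}$, we have
$\nabla|v-\varphi(k)|=\sgn(u-k)\nabla v$. The traces of this field are thus $g^+$ and
$-g^-$. A Hessian is symmetric, so by \ref{B3} the jump of a gradient is parallel to
$n$. Hence $g^+-g^-$ and $g^++g^-$ are both parallel to $n$, that is, $g^\pm=p^\pm n$.
Now \eqref{eq:restricted} becomes
\[
 H(u^+)-p^+=H(u^-)-p^-,\qquad
 \bigl(H(u^+)-p^+-H(k)\bigr)+\bigl(H(u^-)-p^--H(k)\bigr)\le0.
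\]
This is \eqref{eq:jump} for rational $k\in(u^-,u^+)$, and the general case follows by
continuity. The choices $k=u^\pm$ give $p^\pm\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
We use the approximations of Section~\ref{sct:proof}.

(a) Let $A\Subset\R\setminus Z$ be open. Choose a smooth function $\psi$ with
$\psi'\in C_c^\infty(\R\setminus Z)$, $0\le\psi'\le1$ and $\psi'=1$ on $A$. For large
$j$, if $|r|\le\|u_0\|_\infty$ and $\psi'(\varphi_j(r))\ne0$, then $\varphi$ takes no
value in $Z$ on $(r-1/j,r+1/j)$, and so $\varphi_j'(r)\ge l$. We apply
Lemma~\ref{lem:higher} to the two terms of
\[
 D^2\psi(v_j)=\psi'(v_j)D^2v_j+\psi''(v_j)\nabla v_j\otimes\nabla v_j.
\]
The first is bounded in $L^{3/2}(\Sigma_\tau)$ by a constant $C$ independent of $\tau$
and $A$. The second is bounded in $L^{3/2}(\Sigma_\tau)$ too. It tends weakly to zero on
$\{v\in A\}$, since $\psi''(v_j)$ is bounded and tends to zero almost everywhere on that
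set. Hence
\begin{equation}\label{eq:psi}
 D^2\psi(v)\in L^{3/2}(\Sigma_\tau),\qquad
 \|D^2\psi(v)\|_{L^{3/2}(\Sigma_\tau\cap\{v\in A\})}\le C.
\end{equation}

Fix a time $t$ outside a null set, and omit it from the notation. The field
$h:=\nabla v-\nabla\psi(v)$ belongs to $\BV_\loc$ and vanishes almost everywhere on
$\{v\in A\}$. This set has density one at each point of $\{\tilde v\in A\}$. By \ref{B1},
$\tilde h=0$ at $\Hs^{d-1}$-almost every such point. By \ref{B2} we conclude that
\[
 D^2v=D^2\psi(v)\,dx\qquad\text{on }\{\tilde v\in A\}.
\]
Let $A$ increase to $\R\setminus Z$ along a sequence. Then \eqref{eq:psi} gives the first
bound in \eqref{eq:threehalves}. Since $\tilde v$ exists $\Hs^{d-1}$-almost everywhere,
we also see that the singular part of $D^2v$ is concentrated on $\{\tilde v\in Z\}$.
Interpolating with \eqref{eq:hessian}, we get
\[
 \int_{\Sigma_\tau\cap\{v\notin Z\}}|\nabla^2_\ap v|^p
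 \le\Bigl(\int_{\Sigma_\tau}|\nabla^2_\ap v|\Bigr)^{3-2p}
 \Bigl(\int_{\Sigma_\tau\cap\{v\notin Z\}}|\nabla^2_\ap v|^{3/2}\Bigr)^{2p-2}
 \le C\tau^{\frac32-p}.
\]
Summing over $\tau=2^{-i}T$ gives the second bound in \eqref{eq:threehalves}.

It remains to show that $D^c\nabla v$ vanishes on $\{\tilde v=c\}$ for each $c\in Z$. By
Lemma~\ref{lem:modulus}, \ref{B1} and \ref{B2}, at $|D^c\nabla v|$-almost every point $x$
of this set the fields $\nabla v$ and $\nabla|v-c|$ have approximate limits, say $\xi$
and $\xi'$. A $W^{1,1}$ function is differentiable in the $L^1$ sense at each Lebesgue
point of its gradient. Thus, as $r\downarrow0$,
\[
 \frac{v(x+ry)-c}{r}\to\xi\cdot y,\qquad\frac{|v(x+ry)-c|}{r}\to\xi'\cdot y
 \qquad\text{in }L^1_\loc.
\]
So $|\xi\cdot y|$ is a linear function of $y$, which forces $\xi=0$. By \ref{B2}, the set
of such points is $|D\nabla v|$-null.

(b) By Lemma~\ref{lem:higher} and the energy bound, $v\in H^1_\loc(\R^d\times(0,\infty))$.
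Since $\varphi'>0$ almost everywhere, $\varphi^{-1}$ is locally absolutely continuous.
Hence, on almost every line parallel to a coordinate axis of $\R^{d+1}$, the function
$u=\varphi^{-1}(v)$ is continuous, has locally bounded variation, and maps null sets to
null sets. It is therefore locally absolutely continuous on these lines, and
$u\in W^{1,1}(\R^d\times(0,T))$; compare \cite{BG} for this step. In particular
$\Delta v(t)\in L^1(\R^d)$ for almost every $t$, so the singular part of $D^2v(t)$ has
zero trace. Its polar matrix is symmetric, and has rank one by Alberti's theorem
\cite{Alberti}. Such a matrix has nonzero trace, so the singular part vanishes.
\end{proof}

\section{A bounded enthalpy whose heat flux is not \texorpdfstring{$\BV$}{BV}}

We prescribe an expanding liquid region with a rough $C^1$ boundary, and then choose the
initial enthalpy outside it so that the Stefan condition holds. For $f=0$, bounded
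distributional solutions in $C([0,\infty);L^1)$ are unique \cite{BrezisCrandall}, so it
is enough to exhibit one.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\mathbb D\subset\mathbb C=\R^2$ be the unit disc. By a theorem of Rudin \cite{Rudin},
there is a function $g$, holomorphic in $\mathbb D$ and continuous on
$\overline{\mathbb D}$, such that $\int_{\mathbb D}|g'|\,dx=\infty$. We normalize it so
that $|g|\le1/4$, and set
\[
 \Phi(z):=\int_0^z(1+g(\zeta))\,d\zeta,\qquad\Omega:=\Phi(\mathbb D),\qquad\Psi:=\Phi^{-1}.
\]
The map $\Phi$ is bi-Lipschitz and $C^1$ on $\overline{\mathbb D}$. The outer normal to
$\Omega$ at $y=\Phi(z)$ is $n(y)=z\Phi'(z)/|\Phi'(z)|$. Both $\Phi(z)/z$ and $\Phi'(z)$
lie within distance $1/4$ of $1$, so $y\cdot n(y)\ge c>0$ on $\partial\Omega$. In
particular, every $x\notin\Omega$ can be written uniquely as $x=\rho y$ with $\rho\ge1$
and $y\in\partial\Omega$.

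Let $\Theta>0$ be a first Dirichlet eigenfunction of
$-e^{-|y|^2/4}\dive(e^{|y|^2/4}\nabla\,\cdot\,)$ in $\Omega$. Thus, for some $\mu>0$,
\begin{equation}\label{eq:eigen}
 \Delta\Theta+\tfrac12\,y\cdot\nabla\Theta+\mu\Theta=0\quad\text{in }\Omega,
 \qquad\Theta\in H^1_0(\Omega).
\end{equation}
Since $\Phi$ is conformal, $U:=\Theta\circ\Phi\in H_0^1(\mathbb D)$ solves
$\Delta U+B\cdot\nabla U+\mu|\Phi'|^2U=0$ for a bounded field $B$. Hence
$U\in W^{2,p}(\mathbb D)$ for all $p<\infty$, and $\nabla U\neq0$ on $\partial\mathbb D$
by Hopf's lemma. It follows that $\Theta\in C^1(\overline\Omega)$. With $\partial$
denoting the complex derivative,
\[
 \partial^2\Theta=(\partial^2U\circ\Psi)(\Psi')^2+(\partial U\circ\Psi)\,\Psi'',
 \qquad\Psi''\circ\Phi=-g'/(\Phi')^3.
\]
The first term on the right is integrable on $\Omega$. The second is not, because
$|\partial U|$ is bounded below near $\partial\mathbb D$. Therefore
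\begin{equation}\label{eq:notL1}
 D^2\Theta\notin L^1(\Omega).
\end{equation}

Define
\[
 \ell(\rho y):=\frac{2\rho^{-2\mu}|\nabla\Theta(y)|}{y\cdot n(y)}
 \qquad\text{for }\rho\ge1,\ y\in\partial\Omega,
\]
and multiply $\Theta$ by a small constant so that $0\le\ell\le1$. With
$\rho(t):=\sqrt{1+t}$ and $\Omega_t:=\rho(t)\Omega$, set
\[
 u(x,t):=\begin{cases}
 \rho(t)^{-2\mu}\,\Theta(x/\rho(t))&\text{if }x\in\Omega_t,\\
 -\ell(x)&\text{if }x\notin\Omega_t.
 \end{cases}
\]
Then $v=\varphi(u)$ equals $u$ in $\Omega_t$ and vanishes outside, so $v(t)$ is
Lipschitz. By \eqref{eq:eigen}, $\partial_tv=\Delta v$ in $\Omega_t$, and this function is
bounded. At the point $\rho(t)y\in\partial\Omega_t$, the boundary moves outwards with
speed $V=y\cdot n(y)/(2\rho(t))$, and the inner trace of $|\nabla v|$ is
$\rho(t)^{-2\mu-1}|\nabla\Theta(y)|=\ell V$. Hence, as distributions, $\partial_tu$ and
$\Delta v$ are both equal to
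\[
 \bigl(\partial_tv\,dx\res\Omega_t+\ell V\,\Hs^1\res\partial\Omega_t\bigr)\otimes dt.
\]
So $u$ solves the equation, and $\Delta v(t)$ is a finite measure for every $t$.
Integrating the equation gives
$\int_{\Omega_t\setminus\Omega}\ell\,dx=\int v(0)\,dx-\int v(t)\,dx\le\int_\Omega\Theta\,dx$.
Thus $\ell$ is integrable and $u\in C([0,\infty);L^1(\R^2))$. Finally, by
\eqref{eq:notL1} the Hessian of $v(t)$ is not integrable on the bounded open set
$\Omega_t$. Hence $\nabla v(t)\notin\BV_\loc$ for every $t\ge0$.
\end{proof}

\end{document}
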